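\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\T}{\mathsf{T}}

\begin{document}
\title{\bf Critical Exponents of Hawkes Processes with Saturation\\ and Regularly Varying Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical exponents of the nonlinear Hawkes process with rate function $1-e^{-z}$ and a monotone kernel whose tail is regularly varying with index $-\alpha\in(-1,0)$. At the critical point the size of a cascade has tail $x^{-1/\delta+o(1)}$, its duration has tail $t^{-\alpha/\delta+o(1)}$, and immigration at a small rate $h$ sustains the stationary rate $h^{1/\delta+o(1)}$, where $\delta=\max\{2,(1+\alpha)/(1-\alpha)\}$. The mean size of a cascade grows with the same exponent as in the linear model, but its variance does so if and only if $\alpha\le1/3$. Equivalently, we compute the exponents of one-dimensional long-range oriented percolation in the continuum, including the whole regime in which mean-field theory fails.

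\medskip
\noindent\textit{MSC2020 subject classifications.} Primary 60G55, 60K35; secondary 26A12, 82B27.
\end{abstract}

\section{Introduction}

A point process $N$ is called a \textit{Hawkes process} with rate function $f$ if its intensity is
\begin{equation}\label{model}
\Lambda(t)=f\Big(\mu(t)+\beta\int_{(0,t)}\phi(t-s)N(ds)\Big),\quad t\ge0.
\end{equation}
Here $\mu$ is the immigration density, the kernel $\phi$ is a probability density, and $\beta>0$ is the strength of the self-excitation. The linear model $f(z)=z$ goes back to Hawkes \cite{Haw} and is critical at $\beta=1$. Critical processes whose kernel has a tail $\Phi(t):=\int_t^\infty\phi(s)ds$ that is regularly varying with index $-\alpha\in(-1,0)$ have attracted particular interest. They have been fitted to financial data \cite{HBB}, and their nearly critical versions lead to rough volatility \cite{JR}. For constant immigration $\mu\equiv h$, Horst and Xu \cite{HX1,HX2} obtained first- and second-order approximations and functional limit theorems. In particular,
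\begin{equation}\label{linear}
\E[N(t)]=h\,t^{1+\alpha+o(1)}\quad\mbox{and}\quad\Var(N(t))=h\,t^{1+3\alpha+o(1)}.
\end{equation}
The cascade triggered by one event is a critical Galton--Watson tree, so its size has tail of order $x^{-1/2}$ for every kernel.

These results rely on linearity, and so on an intensity that may become arbitrarily large. This paper asks which of them persist when the intensity saturates. We consider
\[
f(z):=1-e^{-z},
\]
which describes potential events that arrive at unit rate and can each be triggered at most once. The rate function $cf(z/c)$ reduces to this one by a change of the time unit. Our results therefore hold for every finite ceiling $c$, and the linear model is the limit $c=\infty$. The branching representation and the resolvent equation are no longer available. The stability theory of Br\'emaud and Massouli\'e \cite{BM} for Lipschitz rates covers $\beta<1$, and the critical point $\beta_c$, at which the mean size of a cascade diverges, is not explicit.

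We prove that saturation changes the critical exponents if and only if $\alpha>1/3$. Let
\begin{equation}\label{exponents}
\delta:=\max\Big\{2,\frac{1+\alpha}{1-\alpha}\Big\}\quad\mbox{and}\quad\zeta:=\min\Big\{2\alpha,\frac{1+\alpha}2\Big\},\quad\mbox{so that}\quad1-\frac1\delta=\frac\alpha\zeta.
\end{equation}
Our main result, Theorem~\ref{main}, states that at $\beta=\beta_c$ the size $X$ and the duration $\tau$ of a cascade, and the stationary rate $\lambda(h)$, satisfy
\[
\P(X\ge x)=x^{-1/\delta+o(1)},\qquad\P(\tau>t)=t^{-\alpha/\delta+o(1)},\qquad\lambda(h)=h^{1/\delta+o(1)}.
\]
For weak immigration, Theorem~\ref{moments} replaces (\ref{linear}) by
\[
\E[N(t)]=h\,t^{1+\alpha+o(1)}\quad\mbox{and}\quad\Var(N(t))=h\,t^{1+\alpha+\zeta+o(1)}.
\]
These results hold for all $\alpha\in(0,1)$ and involve no small parameter. We do not identify the slowly varying corrections or study $\beta>\beta_c$, and the proofs use the particular form of $f$.

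The model is a version of long-range oriented percolation on the time axis. Barato and Hinrichsen \cite{BH} studied its discrete-time analogue by field theory and simulation. Power laws for other nonlinear Hawkes processes have been derived by methods from physics in \cite{KS}. For spread-out long-range oriented percolation in high dimensions, mean-field exponents follow from the lace expansion \cite{CS}. We are not aware of an earlier rigorous computation of the exponents of long-range oriented percolation outside the mean-field regime.

The closest rigorous work is that of Hutchcroft on \textit{unoriented} long-range percolation, which has the same value of $\delta$ in dimension one \cite{Hut3}. We adopt his overall plan. One first bounds the largest cluster in an interval of length $L$ by $L^{(1+\alpha)/2}$, as in \cite{Hut2}. One then shows, with a truncated kernel, that too much activity would force a mean-field relation that cannot hold \cite{Hut3}. His estimates are sharp up to constants, which ours are not.

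Orientation is a serious obstacle in the first step. In the unoriented model, two large clusters in adjacent intervals merge, and iterating this contradicts criticality. In our model an event with many descendants may have very few ancestors, so large cascades need not link up. Criticality only limits the frequency of \textit{hubs}, which have many ancestors \textit{and} many descendants. Our main new idea is that a large cascade must branch, and that reversing one of two branches in time turns a branch point into a hub. We make this comparison scale by scale. For the second step we give a short maximum principle for the function $h/\lambda(h)^{1+\gamma}$.

\medskip
\textit{\textbf{Organization of this paper.}} Section~\ref{S2} contains the graphical construction and a finite-size bound at the critical point. In Section~\ref{S3} we bound the largest cascade, and in Section~\ref{S4} the stationary rate. The critical exponents are derived in Section~\ref{S5}. Appendix~\ref{App} collects the correlation inequalities that we use.

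\medskip
\textbf{Notation.} We write $|S|$ for the cardinality of a set, $|\mu|$ for the integral of a density, and ${\rm RV}^\infty_a$ for the functions that are regularly varying at infinity with index $a$. We put
\[
J:=\beta\phi,\qquad\bar J:=\beta\Phi,\qquad\theta:=\frac1{1+\alpha}>\frac12,\qquad n_\ell:=\ell^{(1+\alpha)/2}.
\]
The value of the constant $C$ is allowed to change between occurrences.

\section{Preliminaries}\label{S2}

Our standing assumption is the following.
\begin{itemize}
\item[\bf(H)] $\phi$ is a non-increasing probability density on $(0,\infty)$, and $\Phi\in{\rm RV}^\infty_{-\alpha}$ for some $\alpha\in(0,1)$.
\end{itemize}
By the monotone density theorem and Karamata's theorem \cite{BGT}, $\phi\in{\rm RV}^\infty_{-1-\alpha}$ and $\int_0^t\Phi\in{\rm RV}^\infty_{1-\alpha}$. Expectations of sums over Poisson points are computed by the Mecke formula \cite{LP} without further mention.

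\subsection{Graphical construction}

The points of a unit-rate Poisson process on $\mathbb R$ are called \textit{sites}. For sites $s<t$ we draw, independently, a Poisson number of arrows from $s$ to $t$ with mean $J(t-s)$. If a directed path, possibly of length zero, leads from $s$ to $t$, then $t$ is a \textit{descendant} of $s$ and $s$ is an \textit{ancestor} of $t$. The law of this graph is invariant under translations. It is also invariant under \textit{reflection}, which reverses time and all arrows.

Let $\mu$ be an immigration density on an interval $I$. Each site $t\in I$ receives a Poisson number of external arrows with mean $\mu(t)$, and is a \textit{seed} if it receives at least one. The \textit{events} are the descendants in $I$ of the seeds. Given the past, a site is an event with the probability in (\ref{model}), so the events form the Hawkes process. For bounded $I$ let
\[
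V(\mu):=\mbox{the number of events},\qquad D(\mu):=\mbox{the largest number of descendants in $I$ of a seed}.
\]
Both increase stochastically with $\mu$, $I$ and $\beta$, and $V(\mu)$ is at most the Poisson number of sites in $I$. Splitting the external arrows shows that for every integer $r\ge1$,
\begin{equation}\label{subadd}
V(r\mu)\le V_1+\dots+V_r\quad\mbox{and}\quad D(r\mu)=\max_{i\le r}D_i,
\end{equation}
where the $V_i$ and $D_i$ are (dependent) copies of $V(\mu)$ and $D(\mu)$.

Each event picks uniformly one of the arrows that reach it from outside or from other events. This defines a forest, whose trees we call \textit{families}. Given everything up to time $t$, the later events form a Hawkes process with immigration density $\mu+\sum_sJ(\cdot-s)$, where the sum is over the events $s\le t$. Its families on $(t,t']$ are the components of the original forest restricted to $(t,t']$. We call this the \textit{restart property}.

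Let $V^{<y}(\mu)$ be the number of events in families of size less than $y$. If it is at least $2sy$ for an integer $s$, these families can be sorted into $s$ disjoint collections with at least $y$ events each. As in \cite{Hut1}, the BK inequality (Proposition~\ref{BK}) yields
\begin{equation}\label{split}
\P(V^{<y}(\mu)\ge2sy)\le\P(V(\mu)\ge y)^s.
\end{equation}
In particular, $\E[V^{<y}(\mu)]\le4y$ whenever $\P(V(\mu)\ge y)\le1/2$.

The \textit{cascade} $\mathcal C$ is the set of descendants of an additional site placed at $0$. We set
\[
\mathcal C_t:=\mathcal C\cap[0,t],\quad X:=|\mathcal C|,\quad X_t:=|\mathcal C_t|,\quad\chi(t):=\E[X_t],\quad\tau:=\sup\mathcal C.
\]
A site is an event if and only if one of its ancestors is a seed. By reflection, the process with constant immigration $h$ on $[0,\infty)$ and the stationary process with immigration $h$ on $\mathbb R$ have the mean intensities
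\begin{equation}\label{dual}
\E[\Lambda(t)]=\E[f(hX_t)]\quad\mbox{and}\quad\lambda(h):=\E[f(hX)],
\end{equation}
respectively. Thus $\lambda$ is the magnetization in the sense of \cite{AB}. Finally, let
\[
F_L(h,g):=-\log\E\big[e^{-gV(h)}\big],\quad\mbox{where $h$ is the constant density on $[0,L]$}.
\]

\begin{lemma}\label{average}
The function $F_L$ is non-decreasing and concave in each variable, and $F_{jL}\ge jF_L$ for integers $j\ge1$. If $\mu$ is a density on $[0,L]$ and $\bar\mu(t):=\ell^{-1}\int_0^\ell\mu(t-a)da$ on $[0,L+\ell]$, then for $g,u>0$,
\[
\E\big[e^{-gV(\bar\mu)}\big]\le\E\big[e^{-gV(\mu)}\big]\quad\mbox{and}\quad\P(D(\mu)\ge u)\le\P(D(\bar\mu)\ge u).
\]
\end{lemma}
\begin{proof}
On a fixed interval, both $\E[e^{-gV(\mu)}]$ and $\P(D(\mu)<u)$ have the form $\E\exp\{-\sum_{t\in\mathcal T}\mu(t)\}$, where the random set $\mathcal T$ does not depend on $\mu$. For the first, mark each site with probability $f(g)$ and take the sites that have a marked descendant. For the second, take the sites with at least $u$ descendants. Both quantities are therefore log-convex in $\mu$. This gives concavity in $h$, and Jensen's inequality on $[0,L+\ell]$ gives the two comparisons. Concavity in $g$ is the log-convexity of Laplace transforms. Deleting all arrows between $j$ consecutive intervals gives $F_{jL}\ge jF_L$.
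\end{proof}

\subsection{The critical point}

As for linear processes, we define $\beta_c:=\sup\{\beta:\E[X]<\infty\}$. The first part of the next proposition follows the argument of \cite{DCT}. The second is a renormalization in the spirit of \cite{NS,Ber,Hut2}.

\begin{proposition}\label{crit}
We have $1\le\beta_c<\infty$, and the following hold at $\beta=\beta_c$.
\begin{enumerate}
\item[(1)] $\chi(t)\ge t/\int_0^t\bar J$ for all $t>0$.
\item[(2)] There are integers $K$ and $L_0$ such that $F_L(h,g)\le K$ whenever $L\ge L_0$ and $hg\le J(2L)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with (2). Since $1+\alpha<2$, we can choose integers $r$ and $L_0$ such that $\phi(8rL)\ge r^{-2}\phi(2L)$ for $L\ge L_0$. Let $K:=2r$ and $\beta<\beta_c$. Suppose that $F_L(h,g)\ge K$ for some $L\ge L_0$ and $hg\le J(2L)$.

Let $V_1,V_2$ count the events in the two halves of $[0,2L]$ under the immigration $h/r$. The second half receives a density of at least $J(2L)V_1\ge hgV_1$. By concavity,
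\[
\E\big[e^{-gV_2/r}\big]\le\E\big[e^{-2\min\{1,gV_1\}}\big]\le e^{-2}+\E\big[e^{-gV_1}\big]\le2e^{-2}\le e^{-1}.
\]
Hence $F_{4rL}(h/r,g/r)\ge2rF_{2L}(h/r,g/r)\ge K$, so our supposition also holds for $(4rL,h/r,g/r)$. It therefore holds for arbitrarily large $L$. This contradicts $F_L(h,g)\le g\E[V(h)]\le LJ(2L)\E[X]\to0$.

The bound in (2) thus holds for all $\beta<\beta_c$. Counting only seeds gives $F_L(1,1)\ge f(1)^2L$ for every $\beta$, so the bound fails for large $\beta$, and $\beta_c<\infty$. Expectations on a bounded interval are continuous in $\beta$, which extends the bound to $\beta_c$.

For (1), let $\varphi(t):=\E\sum_{s\in\mathcal C_t}\bar J(t-s)$. Every member of $\mathcal C$ after time $t$ descends from a site after $t$ that receives an arrow from $\mathcal C_t$. Hence $\chi(T)\le\chi(t)+\varphi(t)\chi(T)$ for all $T$, and $\varphi(t)<1$ implies $\E[X]<\infty$. Since $\varphi(0)=\beta$, we get $\beta_c\ge1$. By continuity in $\beta$, we must have $\varphi\ge1$ at $\beta_c$. Integrating over $[0,t]$ gives (1).
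\end{proof}

A site is an \textit{$(a,b)$-hub} of an interval if it has at least $a$ ancestors and at least $b$ descendants in that interval. Let $H_\ell(a,b)$ be the probability that $[0,\ell]$ contains an $(a,b)$-hub. By reflection, $H_\ell(a,b)=H_\ell(b,a)$.

\begin{corollary}\label{finite}
Let $\beta=\beta_c$ and $\ell\ge L_0$.
\begin{enumerate}
\item[(1)] If $\mu$ is a density on $[0,\ell]$ and $y>C|\mu|/(\ell\phi(\ell))$, then $\P(V(\mu)\ge y)\le1/2$.
\item[(2)] If $abJ(2j\ell)\ge1$ for an integer $j\ge1$, then $H_\ell(a,b)\le C/j$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $|\mu|/(\ell y)\le J(16K\ell)$, then Lemma~\ref{average} and Proposition~\ref{crit} give
\[
f(1)\P(V(\mu)\ge y)\le F_{2\ell}(|\mu|/\ell,1/y)\le F_{8K\ell}(|\mu|/\ell,1/y)/(4K)\le1/4.
\]
For (2), under the immigration $1/a$ a hub is an event with conditional probability at least $f(1)$. Hence $f(1)^2H_\ell(a,b)\le F_\ell(1/a,1/b)\le K/j$.
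\end{proof}

\section{The largest cascade}\label{S3}

In this section $\beta=\beta_c$. Let $M_L$ be the largest number of descendants in $[0,L]$ of a site in $[0,L]$.

\begin{theorem}[Largest cascade]\label{max}
For all $\epsilon,A>0$ we have $\P(M_L\ge L^{(1+\alpha)/2+\epsilon})=O(L^{-A})$ as $L\to\infty$.
\end{theorem}

The proof compares the scales $\ell$ and $k\ell$, where $k$ is an integer that tends to infinity. All lengths lie between $k$ and a fixed power of $k$, so every induction has a bounded number of steps. Sizes may also be taken below a fixed power of $k$, because the number of sites is Poisson.

The letter $R$ denotes a function of $k$ alone with $1\le R=k^{o(1)}$. Like a generic constant, it may increase from one occurrence to the next. A given function of this kind is denoted by $R_0$, and $R$ may depend on it. We write $\varepsilon_k$ for a function of $k$ that decays faster than every power. All estimates are meant for large $k$ and are uniform in the other variables. With these conventions, Corollary~\ref{finite} reads
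\begin{equation}\label{apriori}
\P(V(\mu)\ge y)\le\tfrac12\ \mbox{ if }y>R|\mu|\ell^\alpha,\qquad\mbox{and}\qquad H_\ell(a,b)\le R\,\ell\,(ab)^{-\theta}.
\end{equation}
We abbreviate $n:=n_\ell$, so that $n^{2\theta}=\ell$. We also put $\alpha':=(1+3\alpha)/4$, which lies strictly between $\alpha$ and $(1+\alpha)/2$.

\subsection{Comparison of immigration densities}

The influence on the future of $x$ events in an interval of length $\ell$ is modelled by the density
\[
\nu_x(t):=x(t+\ell)^{-1-\alpha},\quad t\in[0,2k\ell].
\]
We define $\pi(x,u):=\P(x+V(\nu_x)\ge u)$ and $\pi^*(x,u):=\P(D(\nu_x)\ge u)$, so that $\pi^*\le\pi$. By (\ref{subadd}), for real $r\ge1$,
\begin{equation}\label{scale}
\pi(rx,u)\le2r\,\pi\Big(x,\frac u{2r}\Big)\quad\mbox{and}\quad\pi^*(rx,u)\le2r\,\pi^*(x,u).
\end{equation}

\begin{lemma}\label{compare}
The following hold.
\begin{enumerate}
\item[(1)] Let $\mu$ be a density on $[0,k\ell]$ with $|\mu|\le R_0x\ell^{-\alpha}$ and $\mu(t)\le R_0xt^{-1-\alpha}$ for $t>\ell$. Then
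\[
\P(D(\mu)\ge u)\le R\,\pi^*(x,u)\quad\mbox{and}\quad\P(2x+V(\mu)\ge u)\le R\,\pi(x,u/R)+\varepsilon_k.
\]
\item[(2)] If $u\ge k^{\alpha'}x/R_0$, then $\pi(x,u)\le\pi^*(x,u/R)+\varepsilon_k$.
\item[(3)] For $d\in[1,k^4]$ there is $d'\in[1,d]$ such that $\dfrac{\pi(x,u)}d\le\dfrac R{d'}\,\pi\Big(\dfrac xd,\dfrac u{8d'}\Big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s:=\lceil\log^2k\rceil$ and $y:=u/(4s)$. For every density $\mu$, (\ref{split}) gives
\begin{equation}\label{dich}
\P(V(\mu)\ge u/2)\le\P(\mbox{some family has size at least }y)+\P(V(\mu)\ge y)^s.
\end{equation}
The first term is at most $\P(D(\mu)\ge y)$. The second is at most $\varepsilon_k$ if $\P(V(\mu)\ge y)\le1/2$. Since $|\nu_x|(2k\ell)^\alpha\le Ck^\alpha x$, claim (2) follows from (\ref{apriori}).

In (1), the average in Lemma~\ref{average} satisfies $\bar\mu\le\nu_{Rx}$. That lemma and (\ref{scale}) give the first bound. The second bound is trivial if $u\le4x$, so let $u>4x$. If $\P(V(\mu)\ge y)\le1/2$, it follows from (\ref{dich}) and the first bound. Otherwise Lemma~\ref{average} gives $\E[f(V(\bar\mu)/y)]\ge f(1)/2>0.3$, and so $\P(V(\bar\mu)\ge y/10)\ge0.2$. By (\ref{scale}) we then have $R\,\pi(x,u/R)\ge1$.

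For (3), $x+V(\nu_x)$ is at most a sum of $\lceil d\rceil\le2d$ copies $U_i$ of $x/d+V(\nu_{x/d})$. If this sum is at least $u$, then
\[
\frac12\le\sum_i\min\{1,U_i/u\}\mathbf 1_{\{U_i\ge u/(4d)\}}\le\sum_i\sum_{d'}\frac1{d'}\mathbf 1_{\{U_i\ge u/(8d')\}},
\]
where $d'$ runs over the powers of two in $[1,d]$. We take expectations and select the largest term.
\end{proof}

\subsection{Large families must branch}

For an integrable density $\mu$ on an interval of length at most $\ell$, let $\mathcal N_\ell(\mu):=1+(\E[V(\mu)]+|\mu|\ell^\alpha)/n_\ell$. We measure the frequency of large families by
\[
Y(\ell,v):=\sup_\mu\frac{\E\big[\#\{\mbox{families with size in }[v,2v)\}\big]}{\mathcal N_\ell(\mu)}\le\frac{n_\ell}v.
\]
We also put $Y'(\ell,n):=1$, and $Y'(\ell,x):=Y(\ell,x)$ for $x>n$. The essential feature of the next estimate is that $w$ is a product of \textit{two} probabilities.

\begin{lemma}[Branching inequality]\label{branch}
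For $v\ge k^7n_{k\ell}$ there is $x\in[n,2v]$ such that
\[
Y(k\ell,v)\le Rk\,Y'(\ell,x)\,w+\varepsilon_k,
\]
where $w$ has one of the two forms
\[
{\rm(I)}\quad w=\pi(x,v/R)^2,\qquad\quad{\rm(II)}\quad w=\frac uv\,\pi(x,u/R)\,\pi^*(x,v/R)\ \mbox{ for some }u\in[v/k,v].
\]
\end{lemma}
\begin{proof}
Fix a density $\mu$ on $I\subset[0,k\ell]$. Let $t_i$ be uniform on $[i\ell/2,(i+1)\ell/2]$, independently for $i\in\mathbb Z$ and independently of the process. These cuts divide $I$ into at most $3k$ \textit{blocks} of length at most $\ell$. A \textit{piece} is a component of the forest restricted to a block. A \textit{branch} of a piece $S$ is the full subtree rooted at a vertex outside $S$ whose parent is in $S$. Branches lie in later blocks, and different pieces of the same block have disjoint branches.

A piece $S\subset(t_{i-1},t_i]$ induces on the future of $t_i$ the density
\[
\mu_S(t):=\sum_{s\in S}J(t+t_i-s)\le|S|J(t),\quad t\in[0,k\ell].
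\]
Let $\rho:=\ell^{-1}\int_0^\ell\bar J\le R\ell^{-\alpha}$. We call $S$ \textit{good} if $|\mu_S|\le|S|\rho\log^2k$, and \textit{bad} otherwise.

\smallskip
\textbf{Step 1.} \textsl{Most pieces are good.} Condition on the forest, and let $z$ belong to a family of size less than $2v$. The index $i$ of the block of $z$ has two possible values. Fix one of them and condition on $t_{i-1}<z$. Let $s_1<s_2<\cdots$ be the component of $z$ in the forest restricted to $(t_{i-1},\infty)$. If $t_i>z$, the piece of $z$ is $S=\{s_p:s_p\le t_i\}$, and
\[
\frac{|\mu_S|}{|S|}\le\sum_{p<2v}\frac1p\,\bar J(t_i-s_p)\mathbf 1_{\{s_p\le t_i\}}.
\]
The mean of the right side over $t_i$ is at most $C\rho\log k$. Hence $z$ lies in a bad piece with probability at most $C/\log k$.

\smallskip
\textbf{Step 2.} \textsl{Locating the branching.} Let $\T$ be a family with $v\le|\T|<2v$. Its \textit{spine} consists of the vertices whose subtree has more than $|\T|/2$ elements. The spine is a path starting at the root, so it meets at most one piece in each block. Assign each $y\in\T$ to the last spine vertex on the path from the root to $y$. The \textit{load} of a piece $S$ that meets the spine is the number of vertices assigned to members of $S$. It equals $|S|$ plus the sizes of those branches of $S$ whose root is not on the spine.

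By Step 1, with probability at least $1/2$ over the cuts, the bad pieces carry a total load of at most $|\T|/32$. We work on this event.

Suppose first that the last piece $S$ of the spine has load at least $7|\T|/8$. Then $S$ is good. Either $|S|\ge v/8$, or its branches have total size at least $3|\T|/4$. Each branch has size at most $|\T|/2$. In the second case the branches can therefore be divided into two collections, each of total size at least $v/4$. We say that a piece has \textit{type} I if $|S|\ge v/8$ or if such a division exists.

Suppose next that the other pieces of the spine carry a load of more than $|\T|/8$. We discard the bad ones, and those with load below $v/(100k)$. The remaining ones carry a load of at least $v/16$, and each of them has a spine branch of size at least $v/2$. We say that a piece $S$ has \textit{type} II$_u$ if it has a branch of size at least $v/2$, and $|S|$ plus the sizes of its other branches is at least $u$. Let $u$ run over the numbers $2^{-p}v$ in $[v/(200k),v]$. Rounding the loads down to these values, we find in both cases that
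\begin{equation}\label{count}
1\le\#\{\mbox{good pieces of $\T$ of type I}\}+32\sum_u\frac uv\,\#\{\mbox{good pieces of $\T$ of type II}_u\}.
\end{equation}

\smallskip
\textbf{Step 3.} \textsl{Counting pieces.} In each block we merge the good pieces of size less than $n$ into \textit{groups} of size less than $2n$, all but at most one of which have size at least $n$. Every other good piece of size less than $2v$ is a group by itself. A group has \textit{class} $n$ if its size is less than $2n$. It has class $x\in\{2n,4n,\dots\}$ if its size is in $[x,2x)$.

There are at most $3k+V(\mu)/n$ groups of class $n$. By the restart property, each block $B$ carries a Hawkes process with a density $\mu_B$ that is determined by the past and the cuts. Since the cuts have intensity $2/\ell$, we have $\E\sum_B|\mu_B|\le|\mu|+2\rho\E[V(\mu)]$. We apply the definition of $Y$ in each block and use $n_{k\ell}\le kn$. For every class $x$ this gives
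\begin{equation}\label{groups}
\E[\#\{\mbox{groups of class }x\}]\le Rk\,Y'(\ell,x)\,\mathcal N_{k\ell}(\mu).
\end{equation}

Let $G$ be a group of class $x$ and $\mu_G:=\sum_{S\subset G}\mu_S$. Condition on the cuts and on everything up to the end of the block of $G$. The arrows from $G$ to later sites act as external arrows with density $\mu_G$, and the root of each branch receives one of them. By Proposition~\ref{BK}, the probability that $G$ contains at least $p$ pieces of type I, respectively II$_u$, is at most $q^p$, where
\[
q=\P(2x+V(\mu_G)\ge v/8)^2,\quad\mbox{respectively}\quad q=\P(2x+V(\mu_G)\ge u)\,\P(D(\mu_G)\ge v/2).
\]
If $x>n$, then $G$ is a single piece. If $x=n$, then $q\le1/2$ by (\ref{apriori}), because $v\ge k^7n$. In both cases the expected number of such pieces in $G$ is at most $2q$. The density $\mu_G$ satisfies the assumptions of Lemma~\ref{compare}(1), which bounds $q$ in terms of $\pi$ and $\pi^*$.

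We now sum (\ref{count}) over the families, take expectations and use (\ref{groups}). This bounds $Y(k\ell,v)$ by a sum of $O(\log^2k)$ terms, of which we select the largest. A value $u<v/k$ can be replaced by $v/k$ after increasing $R$.
\end{proof}

\begin{corollary}\label{twoseeds}
If the number $x$ in Lemma~\ref{branch} satisfies $x\le v/k^{\alpha'}$, then
\[
Y(k\ell,v)\le Rk\,\frac xn\,\pi^*(n,v/k^3)^2+\varepsilon_k.
\]
\end{corollary}
\begin{proof}
Let $p:=\pi^*(n,v/k^3)$. By Lemma~\ref{compare}(2) and (\ref{scale}),
\[
\pi^*(x,v/R)\le\pi(x,v/R)\le2(x/n)p+\varepsilon_k.
\]
If $x\le v/k^2$, the same bound holds for $\pi(x,u/R)$, and the claim follows from $Y'(\ell,x)\le n/x$.

If $x>v/k^2$, it suffices to show that $Y(\ell,x)\le Rp$. Divide a density $\mu$ on an interval of length at most $\ell$ into $\lceil|\mu|\ell^\alpha/n\rceil\le\mathcal N_\ell(\mu)$ equal parts $\mu'$. By (\ref{apriori}) and Lemma~\ref{compare}(1), we have $q:=\P(D(\mu')\ge x)\le\min\{1/2,Rp\}$. Consider the families of size at least $x$ whose root picks an arrow from a given part. By Proposition~\ref{BK}, their expected number is at most $\sum_{i\ge1}q^i\le2q$. Summing over the parts proves the claim.
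\end{proof}

\subsection{From branch points to hubs}

Hubs satisfy an inequality opposite to that of Lemma~\ref{branch}. One of the two probabilities now describes growth into the future, and the other growth into the past.

\begin{lemma}[Creation and growth of hubs]\label{hubs}
The following hold.
\begin{enumerate}
\item[(1)] $\pi^*(n,u)^2\le Rk^2H_{4k\ell}(u,u)$.
\item[(2)] If $ab\ge k^6n^2$, then for all $a',b'>0$,
\[
k\,H_{R_0\ell}(a/R_0,b/R_0)\,\pi(a,a')\,\pi(b,b')\le R\,H_{Rk\ell}(a'/R,b'/R).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $W$ be the number of sites in $[0,2k\ell]$ with at least $u$ descendants in that interval. Since $\nu_n\le1/n$, we have $\pi^*(n,u)\le\E[1\wedge(W/n)]$. Let $W'$ be the number of sites in $[-2k\ell,0]$ with at least $u$ ancestors in that interval. It is an independent copy of $W$. An arrow from one of these $W'$ sites to one of the $W$ sites creates a $(u,u)$-hub. Hence
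\[
H_{4k\ell}(u,u)\ge\E\big[f(WW'J(4k\ell))\big]\ge\frac1{Rk^2}\E\Big[1\wedge\frac{WW'}{n^2}\Big]\ge\frac{\pi^*(n,u)^2}{Rk^2}.
\]

(2) Let $B_1,\dots,B_k$ be consecutive intervals of length $R_0\ell$. Each of them has an $(a/R_0,b/R_0)$-hub with probability $p:=H_{R_0\ell}(a/R_0,b/R_0)$. By (\ref{apriori}), $p\le Rk^{-6\theta}\le k^{-3}$. Let $z_i$ be the first such hub of $B_i$, if there is one.

The descendants of $z_i$ in $B_i$ induce on the future of $B_i$ a density of at least $(b/R_0)J(t+R_0\ell)\ge\nu_{b/R_1}(t)$, for some $R_1=k^{o(1)}$ with $R_1\ge R_0$. Let $A_i^+$ be the event that $z_i$ exists and has at least $b'/(2R_1)$ descendants in $B_i$ extended by $2k\ell$ to the right. Define $A_i^-$ in the same way, with $a'/(2R_1)$ ancestors and an extension to the left. Given the graph in $B_i$, these two events are independent. By (\ref{scale}) and reflection, the event $E_i:=A_i^-\cap A_i^+$ satisfies
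\begin{equation}\label{Ei}
\P(E_i)\ge p\,\pi(a,a')\,\pi(b,b')/(2R_1)^2.
\end{equation}

Let $H:=H_{5R_0k\ell}(a'/(2R_1),b'/(2R_1))$, so that $\P(\bigcup_iE_i)\le H$. It remains to control the overlap of the events $E_i$. Put $q^\pm:=\P(A_i^\pm)$. The events $A_1^-$ and $A_2^+$ are independent, and neither involves the arrows from $B_1$ to $B_2$. On their intersection, $z_2$ is a descendant of $z_1$ with conditional probability at least $f(abR_0^{-2}J(2R_0\ell))\ge1/2$. Therefore $q^-q^+\le2H$.

For $i<j<l$, the event $A_i^-$, the existence of $z_j$, and the event $A_l^+$ depend on disjoint time intervals. Hence $\P(E_i\cap E_j\cap E_l)\le q^-pq^+\le2k^{-3}H$. The number $Z$ of events $E_i$ that occur satisfies $Z\le2\cdot\mathbf 1_{\{Z\ge1\}}+\binom Z3$. It follows that $\sum_i\P(E_i)\le3H$, and (\ref{Ei}) completes the proof.
\end{proof}

We can now compare families with hubs. In case (II) one of the two branches may be smaller than the family, and the parameters $d_1,d_2$ below record this loss. The loss does not accumulate, because the other branch grows from a single seed and can be used to restore one side of the hub to full size.

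\begin{proposition}\label{YH}
For $v\ge k^7n_\ell$ there are $d_1\in[1,k^3]$ and $d_2\in[1,k^4]$ such that
\begin{equation}\label{YHeq}
Y(\ell,v)\le\frac{Rk^{16}}{d_1d_2}\,H_{R\ell}\Big(\frac v{Rd_1},\frac v{Rd_2}\Big)+\varepsilon_k.
\end{equation}
Consequently,
\begin{equation}\label{poly}
Y(\ell,v)\le Rk^{16}(n_\ell/v)^{2\theta}.
\end{equation}
\end{proposition}
\begin{proof}
Since $\theta<1$, (\ref{poly}) follows from (\ref{YHeq}) and (\ref{apriori}). If $\ell\le k^2$, then $Y(\ell,v)\le\varepsilon_k$, because the number of sites is Poisson. We assume (\ref{YHeq}) for the length $\ell$ and prove it for $k\ell$. Let $v\ge k^7n_{k\ell}$, and take $x$ and $w$ from Lemma~\ref{branch}.

If $x<k^7n$, then $x\le v/k^{\alpha'}$. Corollary~\ref{twoseeds} and Lemma~\ref{hubs}(1) give
\[
Y(k\ell,v)\le Rk^{10}H_{4k\ell}(v/k^3,v/k^3)+\varepsilon_k,
\]
which is (\ref{YHeq}) with $d_1=d_2=k^3$.

If $x\ge k^7n$, let $d_1,d_2$ be given by the induction hypothesis for $Y(\ell,x)$. We claim that
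\begin{equation}\label{deficit}
\frac w{d_1d_2}\le\frac R{d_1'd_2'}\,\pi\Big(\frac x{d_1},\frac v{Rd_1'}\Big)\,\pi\Big(\frac x{d_2},\frac v{Rd_2'}\Big)
\end{equation}
for some $d_1',d_2'\in[1,k^4]$, one of which is at most $k^3$. In case (I), we apply Lemma~\ref{compare}(3) to both factors and obtain $d_i'\le d_i$. In case (II), (\ref{scale}) gives $\pi^*(x,v/R)/d_2\le2\pi(x/d_2,v/R)$, so we can take $d_2'=1$. Lemma~\ref{compare}(3), applied to $\pi(x,u/R)/d_1$, provides some $d'\le d_1$. We then take $d_1':=d'v/u\le k^4$. This proves (\ref{deficit}).

Since $x^2/(d_1d_2)\ge k^7n^2$, Lemma~\ref{hubs}(2) applies with $a=x/d_1$ and $b=x/d_2$. Together with (\ref{deficit}) it yields
\[
Y(k\ell,v)\le Rk^{16}\cdot k\,H_{R\ell}\Big(\frac x{Rd_1},\frac x{Rd_2}\Big)\frac w{d_1d_2}+\varepsilon_k\le\frac{Rk^{16}}{d_1'd_2'}\,H_{Rk\ell}\Big(\frac v{Rd_1'},\frac v{Rd_2'}\Big)+\varepsilon_k.
\]
As $H$ is symmetric, we may exchange $d_1'$ and $d_2'$ if necessary.
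\end{proof}

\subsection{Proof of Theorem~\ref{max}}

The exponent $2\theta$ in (\ref{poly}) is larger than one, and this allows the bound to improve itself. The constants $C_1,C_2$ below depend only on $\alpha$.

\smallskip
\textbf{Step 1.} \textsl{A bound on $\pi^*$.} Let $C_1:=18/(2\theta-1)$ and $y:=k^{C_1}n$. We have $\mathcal N_{2k\ell}(\nu_n)\le C+\E[V(\nu_n)]/n$. By (\ref{poly}), the sum of $2vY(2k\ell,v)$ over $v=y,2y,4y,\dots$ is at most $Rk^{17-C_1(2\theta-1)}n\le n/2$. By (\ref{split}) and (\ref{apriori}), the families of size less than $y$ contribute at most $4y$ to $\E[V(\nu_n)]$. Hence
\[
\E[V(\nu_n)]\le4y+Cn+\tfrac12\E[V(\nu_n)],
\]
and so $\mathcal N_{2k\ell}(\nu_n)\le Ck^{C_1}$. For $v\ge k^{12}n_{k\ell}$ it now follows from (\ref{dich}) that
\begin{equation}\label{pistar}
\pi^*(n,v/k^3)\le\P(V(\nu_n)\ge v/k^3)\le Rk^{C_1}\sup_{v'\ge v/k^4}Y(2k\ell,v')+\varepsilon_k.
\end{equation}

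\smallskip
\textbf{Step 2.} \textsl{Iteration.} For an integer $j\ge1$ and $b\ge0$, let $y_j(b)\in[-\infty,0]$ be the supremum of $\limsup_k\log_kY(\ell_k,v_k)$ over all sequences with $k^j\le\ell_k=O(k^j)$ and $v_k\ge k^bn_{\ell_k}$. Note that $y_j(b)=-\infty$ for $b>j$.

Let $b\ge12$ and $v\ge k^bn_{k\ell}$, and apply Lemma~\ref{branch}. If $x>v/k^{\alpha'}$, then $x\ge k^{b+(1-\alpha)/4}n$ and $Y(k\ell,v)\le RkY(\ell,x)+\varepsilon_k$. Otherwise we use Corollary~\ref{twoseeds} with $x\le v$. We bound both factors $\pi^*$ by (\ref{pistar}), and one of them further by (\ref{poly}). The two cases give
\[
y_{j+1}(b)\le\max\Big\{1+y_j\Big(b+\frac{1-\alpha}4\Big),\ C_2-(2\theta-1)b+y_{j+1}(b-5)\Big\}.
\]
Fix $r\ge4/(1-\alpha)$, and choose $b_r\ge12$ with $(2\theta-1)b_r\ge C_2+5r+1$. Put $z_j:=\sup_{b\ge0}\{y_j(b)+rb\}$, which is at most $rj$. Treating $b\le b_r$ and $b>b_r$ separately, we get $z_{j+1}\le\max\{rb_r,z_j,z_{j+1}-1\}$. By induction, $z_j\le rb_r$ for all $j$. Thus $y_j(b)\le r(b_r-b)$.

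\smallskip
\textbf{Step 3.} \textsl{Conclusion.} With $k=\lfloor L^{1/j}\rfloor$ and $b=\epsilon j$ we obtain
\[
\sup_{v\ge L^\epsilon n_L}Y(L,v)\le L^{rb_r/j-r\epsilon+o(1)}.
\]
Choosing first $r$ and then $j$ large shows that the left side decays faster than every power of $L$.

Finally, take $\mu\equiv1/L$ on $[0,L]$, for which $\mathcal N_L(\mu)\le3L$. If there are at most $2L$ sites, a given site is the only seed with probability at least $1/(CL)$. Its family then consists of all its descendants in $[0,L]$. Hence
\[
\P(M_L\ge L^\epsilon n_L)\le CL^2\log L\cdot\sup_{v\ge L^\epsilon n_L}Y(L,v)+e^{-L/C},
\]
and the theorem follows.\hfill$\Box$

\begin{corollary}\label{chi}
At $\beta=\beta_c$ we have $\chi(t)=t^{\alpha+o(1)}$ and $\E[X_t^2]\le t^{\alpha+\zeta+o(1)}$ as $t\to\infty$.
\end{corollary}
\begin{proof}
Let $y:=t^\epsilon n_t$. The expected number of sites in $[0,t]$ with at least $y$ descendants in $[0,2t]$ is at least $t\P(X_t\ge y)$. By Theorem~\ref{max} and the Cauchy--Schwarz inequality, $\P(X_t\ge y)$ and $\E[X_t^2;X_t\ge y]$ decay faster than every power of $t$.

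Take $\mu\equiv1/y$ on $[0,2t]$. Corollary~\ref{finite}(1) gives $\P(V(\mu)\ge y)\le1/2$ for large $t$. By (\ref{split}) and Theorem~\ref{max}, $\E[V(\mu)]\le4y+o(1)$. On the other hand, (\ref{dual}) gives
\[
\E[V(\mu)]\ge t\,\E[f(X_t/y)]\ge t(\chi(t)-o(1))/(2y).
\]
Hence $\chi(t)\le Ct^{\alpha+2\epsilon}$. The matching lower bound is Proposition~\ref{crit}(1). For the second moment we combine $\E[X_t^2]\le y\chi(t)+o(1)$ with the bound $\E[X_t^2]\le\chi(t)^3$ of Corollary~\ref{pairs}.
\end{proof}

\section{The stationary rate}\label{S4}

In this section we bound $\lambda(h)$ from above. We let $\beta$ vary in $[\beta_c/2,\beta_c]$. By monotonicity, Theorem~\ref{max} and the upper bound on $\chi$ hold uniformly in this range. Since $\lambda$ is concave, the function
\[
Q(h):=h/\lambda(h)
\]
is non-decreasing. Fix $\gamma>\delta-1=\max\{1,2\alpha/(1-\alpha)\}$, and define $\eta,\kappa>0$ by
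\[
\frac\alpha\gamma=\frac{1-\alpha}2-4\eta\quad\mbox{and}\quad\kappa:=\alpha(1-\alpha)\eta.
\]
For a large parameter $\xi$ we set
\[
L:=\xi^{1-\kappa},\qquad U:=L\xi^{\alpha\eta},\qquad T:=\xi^{1+\eta},\qquad\sigma:=\bar J(L).
\]
An arrow is \textit{short} if its length is at most $L$, and \textit{long} otherwise. Let $X_t'$ be defined like $X_t$, using short arrows only. Then
\[
\Psi(z):=\frac1U\int_0^U\E[f(zX_t')]\,dt
\]
is the mean rate on $[0,U]$ of the process with short arrows and immigration $z$. The function $\Psi(z)/z$ is convex, because $f(zx)/z=\int_0^xe^{-zu}du$. The next proposition shows that when the rate is high, the long arrows act like additional immigration.

\begin{proposition}[Mean-field relation]\label{MF}
Fix $c>0$. As $\xi\to\infty$, uniformly in $\beta\in[\beta_c/2,\beta_c]$ and in all $h$ with $Q(h)\ge c\xi^{-\alpha}$ and $\lambda(h)\ge c\xi^{-\alpha/\gamma}$,
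\[
\big|\Psi(h+\sigma\lambda(h))-\lambda(h)\big|\le\xi^{-\kappa+o(1)}\lambda(h).
\]
\end{proposition}
\begin{proof}
We write $\lambda=\lambda(h)$. Let $N$ be the stationary process. Let $N^0\le N$ be the process generated by the seeds in $[0,\infty)$, and $\lambda^0(t):=\E[f(hX_t)]$ its mean intensity.

\smallskip
\textbf{Step 1.} \textsl{Relaxation.} Suppose that a site at $t>0$ belongs to $N$ but not to $N^0$. Then none of its ancestors in $[0,t]$ is a seed, and one of them receives an arrow from an event before time $0$. Those events are independent of the graph on $[0,t]$. By reflection,
\[
\lambda-\lambda^0(t)\le\lambda\,\E\Big[e^{-hX_t}\sum_{s\in\mathcal C_t}\bar J(t-s)\Big].
\]
If $s\le t$ is the $i$-th member of $\mathcal C$, then $X_t\ge i$. Moreover, $\E\sum_{i=1}^Xe^{-hi}\le\lambda/h\le\xi^\alpha/c$. We average over $t\in[0,T/2]$ and use that $\lambda^0$ is non-decreasing. This gives
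\begin{equation}\label{relax}
\lambda-\lambda^0(T/2)\le\frac{C\lambda\xi^\alpha}T\int_0^T\bar J\le\xi^{-\alpha\eta+o(1)}\lambda.
\end{equation}

\smallskip
\textbf{Step 2.} \textsl{Concentration.} The process $Z_t:=\int_{(-\infty,t-L)}J(t-s)N(ds)$ is stationary with mean $\sigma\lambda$. Let $Z^0\le Z_T$ be defined like $Z_T$, with $N^0$ in place of $N$. Since $\E[Z^0]\ge(\sigma-\bar J(T/2))\lambda^0(T/2)$, (\ref{relax}) yields
\[
\E[Z_T-Z^0]\le\xi^{-\alpha\eta+o(1)}\sigma\lambda.
\]
By Corollary~\ref{pairs}, Theorem~\ref{max} and the bound $J(L)\le C\sigma/L$,
\[
\Var(Z^0)\le J(L)\,\E[M_TZ^0]\le\xi^{o(1)}\frac{T^{(1+\alpha)/2}}{L\lambda}(\sigma\lambda)^2\le\xi^{-2\eta+o(1)}(\sigma\lambda)^2.
\]
The last step uses $\lambda\ge c\xi^{-(1-\alpha)/2+4\eta}$ and $\kappa\le\eta$. Consequently, $\E|Z_t-\sigma\lambda|\le\xi^{-\alpha\eta+o(1)}\sigma\lambda$ for all $t$.

\smallskip
\textbf{Step 3.} \textsl{Coupling.} Call a site $t\in[0,U]$ \textit{activated} if it receives an external arrow, a long arrow from an event, or a short arrow from an event before time $0$. The events of $N$ in $[0,U]$ are the sites that are reached from activated sites along short arrows. Given the past, and independently of the short arrows within $[0,U]$, a site at $t$ is activated with probability $f(h+Z_t+B_t)$. Here $B_t$ is the contribution of the short arrows from before time $0$, and $\int_0^U\E[B_t]dt\le\lambda\int_0^L\bar J$.

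We may therefore generate the activations successively, by comparing independent uniform marks with $f(h+Z_t+B_t)$. Comparing the same marks with $f(h+\sigma\lambda)$ generates the process that defines $\Psi(h+\sigma\lambda)$. Sites at which the two decisions differ occur with intensity at most $|Z_t-\sigma\lambda|+B_t$. The two processes differ only at descendants of such sites. The descendants of a site are independent of the past, and their mean number in $[0,U]$ is at most $\chi(U)$. Hence
\[
|\Psi(h+\sigma\lambda)-\lambda|\le\chi(U)\Big(\E|Z_0-\sigma\lambda|+\frac\lambda U\int_0^L\bar J\Big)\le\xi^{o(1)}\Big(\frac UL\Big)^\alpha\Big(\xi^{-\alpha\eta}+\frac LU\Big)\lambda=\xi^{-\kappa+o(1)}\lambda.\qedhere
\]
\end{proof}

\begin{theorem}\label{rate}
For every $\gamma>\delta-1$ there is a constant $C$ such that $\lambda(h)\le Ch^{1/(1+\gamma)}$ for all $h>0$ and $\beta\le\beta_c$.
\end{theorem}
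\begin{proof}
We have $\lambda(h)=\sup_t\E[f(hX_t)]$, and each term is continuous and non-decreasing in $\beta$. It therefore suffices to bound $Q/\lambda^\gamma$ away from zero, uniformly in $\beta\in[\beta_c/2,\beta_c)$.

For such $\beta$ we have $Q(h)\ge\max\{h,1/\E[X]\}$ and $\lambda(0+)=0$. The function $Q/\lambda^\gamma$ thus tends to infinity at $0$ and at $\infty$, and attains its minimum at some $h_1$. Suppose that this minimum tends to zero along a sequence of values of $\beta$. We write $\lambda_i:=\lambda(h_i)$ and $Q_i:=Q(h_i)$, and choose $h_0<h_1<h_2$ with
\[
\lambda_0=\lambda_1/2\quad\mbox{and}\quad Q_2=(3/2)^\gamma Q_1.
\]
By monotonicity and the minimality of $h_1$,
\begin{equation}\label{minimal}
2^{-\gamma}Q_1\le Q_0\le Q_1\quad\mbox{and}\quad\lambda_1\le\lambda_2\le3\lambda_1/2.
\end{equation}
Let $\xi:=Q_1^{-1/\alpha}$. Then $\xi\to\infty$ and eventually $\lambda_1\ge\xi^{-\alpha/\gamma}$, so Proposition~\ref{MF} applies to $h_0$, $h_1$ and $h_2$. The ratio $Q_1/\sigma=\xi^{-\alpha\kappa+o(1)}$ tends to zero, but more slowly than the relative error in that proposition. With $z_i:=h_i+\sigma\lambda_i=\lambda_i(\sigma+Q_i)$ we obtain
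\[
\psi_i:=\frac{\Psi(z_i)}{z_i}=\frac{1+o(Q_1/\sigma)}{\sigma+Q_i}=\frac1\sigma-\frac{Q_i+o(Q_1)}{\sigma^2},\quad i=0,1,2.
\]
Moreover, $z_1-z_0=(\frac12+o(1))\sigma\lambda_1$ and $0<z_2-z_1\le(\frac12+o(1))\sigma\lambda_1$. The convexity of $\Psi(z)/z$ gives
\[
(\psi_0-\psi_1)(z_2-z_1)\ge(\psi_1-\psi_2)(z_1-z_0).
\]
By (\ref{minimal}), this implies in the limit that $1-(1/2)^\gamma\ge(3/2)^\gamma-1$. That is false, because $\gamma>1$ makes $x^\gamma$ strictly convex.
\end{proof}

\section{Critical exponents of Hawkes processes}\label{S5}

We now combine the upper bounds of the last two sections. The Cauchy--Schwarz inequality shows that both are sharp. Recall the exponents $\delta$ and $\zeta$ from (\ref{exponents}).

\begin{theorem}[Critical exponents]\label{main}
Assume {\bf(H)} and let $\beta=\beta_c$. The following hold as $t,x\to\infty$ and $h\to0$.
\begin{enumerate}
\item[(1)] (Growth) $\E[X_t]=t^{\alpha+o(1)}$ and $\Var(X_t)=t^{\alpha+\zeta+o(1)}$.
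\item[(2)] (Size) $\P(X\ge x)=x^{-1/\delta+o(1)}$. In particular, the critical cascade is almost surely finite.
\item[(3)] (Stationary rate) $\lambda(h)=h^{1/\delta+o(1)}$.
\item[(4)] (Duration) $\P(\tau>t)=t^{-\alpha/\delta+o(1)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By (\ref{dual}) and Theorem~\ref{rate},
\begin{equation}\label{trunc}
\P(X\ge x)\le\E[X\wedge x]/x\le\lambda(1/x)/f(1)\le x^{-1/\delta+o(1)}.
\end{equation}
Let $x:=t^{\zeta-\epsilon}$ for a small $\epsilon>0$. Since $1-1/\delta=\alpha/\zeta$, Corollary~\ref{chi} gives $\E[X\wedge x]=o(\chi(t))$. For large $t$ it follows that
\[
\tfrac14\chi(t)^2\le\E[X_t;X_t\ge x]^2\le\E[X_t^2]\,\P(X\ge x).
\]
The left side equals $t^{2\alpha+o(1)}$. The two factors on the right are at most $t^{\alpha+\zeta+o(1)}$ and $t^{\alpha-\zeta+\epsilon+o(1)}$. Therefore
\[
\E[X_t^2]\ge t^{\alpha+\zeta-\epsilon+o(1)}\quad\mbox{and}\quad\P(X\ge t^{\zeta-\epsilon})\ge t^{\alpha-\zeta+o(1)}.
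\]
Letting $\epsilon\to0$ proves (2). It also proves (1), because $\zeta>\alpha$. Claim (3) follows from (2) and (\ref{trunc}).

Given $\mathcal C_t$, the number of later sites that receive an arrow from $\mathcal C_t$ is Poisson. Its mean lies between $\int_t^\infty f(X_tJ(u))du$ and $\sum_{s\in\mathcal C_t}\bar J(t-s)$. The upper bound, monotonicity and Jensen's inequality give
\[
\P(\tau>t)\le\frac1t\int_0^t\E\Big[f\Big(\sum_{s\in\mathcal C_u}\bar J(u-s)\Big)\Big]du\le\lambda\Big(\frac1t\int_0^t\bar J\Big)=t^{-\alpha/\delta+o(1)}.
\]
For large $t$, the lower bound is at least $1/2$ on the event $\{X_t\ge1/\bar J(t)\}$. Hence
\[
\P(X\ge1/\bar J(t))\le\P(X_t\ge1/\bar J(t))+\P(\tau>t)\le C\,\P(\tau>t),
\]
and (4) follows from (2).
\end{proof}

We finally turn to the counterpart of (\ref{linear}). For fixed $h$ the mean of $N(t)$ grows linearly, with slope $\lambda(h)$. The critical behavior becomes visible when $h$ decreases with the length of the observation window.

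\begin{theorem}[Mean and variance]\label{moments}
Assume {\bf(H)} and let $\beta=\beta_c$. Let $N$ be the process {\rm(\ref{model})} on $[0,t]$ with constant immigration $h=t^{-a}$, where $a>0$ is fixed. There are two regimes as $t\to\infty$.
\begin{enumerate}
\item[(1)] If $a\le\zeta$, then $\E[N(t)]=h^{1/\delta}\,t^{1+o(1)}$.
\item[(2)] If $a>\zeta$, then $\E[N(t)]=h\,t^{1+\alpha+o(1)}$ and $\Var(N(t))=h\,t^{1+\alpha+\zeta+o(1)}$.
\end{enumerate}
\end{theorem}
\begin{proof}
By (\ref{dual}), $\E[N(t)]\le t\min\{h\chi(t),\lambda(h)\}$. With $u:=\min\{t/2,h^{-1/\zeta+\epsilon}\}$, Corollary~\ref{chi} gives
\[
\E[N(t)]\ge\frac t2\big(h\chi(u)-h^2\E[X_u^2]\big)=t\,h\,u^{\alpha+o(1)}.
\]
Letting $\epsilon\to0$ proves both statements about the mean. By Corollary~\ref{pairs}, $\Var(N(t))\le ht\,\E[X_t^2]$, which is the required upper bound on the variance.

For the lower bound, condition on the graph in $[0,t]$. Let $a_z$ and $b_z$ be the numbers of ancestors and descendants in $[0,t]$ of a site $z$. The seed indicators are independent with mean $f(h)$. Projecting $N(t)$ onto them, we get from Bessel's inequality that
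\[
\Var(N(t))\ge f(h)e^{-h}\,\E\Big[\sum_z\Delta_z^2\Big],\quad\mbox{where}\quad\Delta_z:=\sum_{y\text{ descendant of }z}e^{-h(a_y-1)}.
\]
The expected number of pairs $(z,y)$ in which $y$ descends from $z$ is $\int_0^t\chi=t^{1+\alpha+o(1)}$. The pairs with $a_y>1/h$ contribute at most $th\,\E[X_t^2]$. The pairs with $b_z<x:=t^{\zeta-\epsilon}$ contribute at most $t\,\E[X\wedge x]$. For $a>\zeta$ both contributions are of smaller order, so $\E\sum_z\Delta_z\mathbf 1_{\{b_z\ge x\}}\ge t^{1+\alpha+o(1)}$. By the Cauchy--Schwarz inequality and (\ref{trunc}),
\[
\E\Big[\sum_z\Delta_z^2\Big]\ge\frac{t^{2+2\alpha+o(1)}}{t\,\P(X\ge x)}\ge t^{1+\alpha+\zeta-\epsilon+o(1)}.\qedhere
\]
\end{proof}

\subsection*{Examples}

Condition {\bf(H)} holds for the Omori kernel $\phi(t)=\alpha(1+t)^{-1-\alpha}$. It also holds for the Mittag-Leffler densities, which are completely monotone and define the fractional Hawkes processes considered in \cite{HX1}. For either kernel with $\alpha=1/2$ we obtain
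\[
\P(X\ge x)=x^{-1/3+o(1)},\qquad\P(\tau>t)=t^{-1/6+o(1)},\qquad\lambda(h)=h^{1/3+o(1)}.
\]
The variance exponent $5/2$ in (\ref{linear}) becomes $9/4$, however high the ceiling on the intensity is.

\appendix
\section{Some inequalities for disjoint occurrence}\label{App}

We consider the graph on a bounded interval. Its sites may carry finitely many independent Bernoulli marks, such as being a seed, whose probabilities depend on time. A property of finite marked directed graphs is \textit{increasing} if it is preserved when sites, arrows or marks are added.

\begin{proposition}[BK inequality]\label{BK}
Let $A_1,\dots,A_s$ be increasing properties. The probability that there are $s$ disjoint sets of sites, the $i$-th of which induces a subgraph with property $A_i$, is at most $\prod_i\P(A_i)$.
\end{proposition}
\begin{proof}
Divide the interval into cells of length $\epsilon$. Occupy each cell independently with probability $\epsilon$, and average the probabilities of marks and arrows over the cells. This model has finitely many independent Bernoulli variables, and disjoint sets of sites involve disjoint sets of variables. In this setting the claim is the inequality of van den Berg and Kesten \cite{BK}. The averaged probabilities are bounded and converge in $L^1$ as $\epsilon\to0$. Hence the law of the marked graph, with its sites numbered in order of time, converges in total variation.
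\end{proof}

The second bound below is the tree-graph inequality of Aizenman and Newman \cite{AN}.

\begin{corollary}\label{pairs}
For a Hawkes process $N$ on a bounded interval and a bounded measurable $g\ge0$,
\[
\Var\Big(\int g\,dN\Big)\le\E\Big[\sum_{\text{families }\T}\Big(\sum_{y\in\T}g(y)\Big)^2\Big].
\]
Moreover, $\E[X_t^2]\le\chi(t)^3$.
\end{corollary}
\begin{proof}
Mark each site $y$ red, and independently blue, with probability $\epsilon g(y)$. Apply Proposition~\ref{BK} to the properties that some event is red and that some event is blue. Dividing by $\epsilon^2$ and letting $\epsilon\to0$ gives
\begin{equation}\label{pairBK}
\E\Big[\sum g(y)g(y')\Big]\le\Big(\E\int g\,dN\Big)^2,
\end{equation}
where the sum is over the ordered pairs that are reached from seeds by disjoint paths. Pairs in different families are of this kind, which proves the first claim.

For $y,y'\in\mathcal C_t$ there is $z\in\mathcal C_t$ from which $y$ and $y'$ are reached by paths that share only $z$. By (\ref{pairBK}) with the immigration density $J(\cdot-z)$, the expected number of such pairs for a given $z$ is at most $1+2(\chi(t)-1)+(\chi(t)-1)^2=\chi(t)^2$. This number is independent of whether $z\in\mathcal C_t$. Summing over $z$ proves the second claim.
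\end{proof}

\end{document}
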